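\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=70pt]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{inner}{Theorem}
\newenvironment{restate}[1]{\renewcommand\theinner{#1}\inner}{\endinner}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\guts}{guts}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[Renormalized volume, Hausdorff dimension, and finite covers]
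{Renormalized volume, Hausdorff dimension, and Schottky fillings of finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the renormalized volume of a convex co-compact hyperbolic $3$-manifold from above by the area of its conformal boundary times an explicit function of the Hausdorff dimension $\delta$ of its limit set. The function vanishes at $\delta=1$, and equality characterizes round circles as limit sets. It follows that Schottky manifolds with $\delta\leq1$ have negative renormalized volume, and that acylindrical manifolds have $\delta>1.276$. We also prove Maldacena's conjecture up to finite covers: every closed Riemann surface of genus $g\geq2$ has an unramified cover, of degree depending only on $g$, which bounds a Schottky manifold of negative renormalized volume.
\end{abstract}

\maketitle

\section{Introduction and results}

A convex co-compact hyperbolic $3$-manifold $M=\HH^3/\Gamma$ divides the Riemann sphere into two parts, and each of them provides a basic invariant. The limit set has a \emph{Hausdorff dimension} $\delta(M)$, which governs the growth of $\Gamma$ and the bottom of the spectrum of $M$. The domain of discontinuity has a hyperbolic metric, from which one defines the \emph{renormalized volume} $V_R(M)$. In this work we prove an inequality between the two invariants, and we study the sign of the second one.

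When the boundary is incompressible, $V_R$ is non-negative, by Bridgeman, Brock and Bromberg \cite{BBB}. When it is compressible, $V_R$ is unbounded below. Cremaschi and Giovannini \cite{CG} showed, by estimating the Schwarzian derivative on long tubes, that it behaves like $-\pi^3/\ell$ as a compressible curve of length $\ell$ is pinched. Far from such degenerations the sign is much harder to determine, and it matters in the AdS/CFT correspondence, where the filling of least renormalized volume dominates. A conjecture attributed to Maldacena (see \cite{VP,CGS}) predicts that every closed Riemann surface of genus at least $2$ is the conformal boundary of a \emph{Schottky manifold}, that is, a convex co-compact handlebody, with $V_R<0$.

Negative fillings have been found under several hypotheses. Vargas Pallete \cite{VP} and Cremaschi, Giovannini and Schlenker \cite{CGS} treat surfaces with sufficiently short curves, and \cite{CGS} also treats surfaces with a reflection. Brock and Vargas Pallete \cite{BVP} treat classical Schottky groups whose defining planes are far apart.

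Our first result applies to every convex co-compact manifold. For $\delta\in(0,2)$ let
\[
\Phi(\delta)=\int_1^\delta\frac{dx}{x^2(2-x)^2}
=\frac14\log\frac{\delta}{2-\delta}+\frac{\delta-1}{2\delta(2-\delta)}~.
\]

\begin{thm}\label{main}
Let $M$ be a convex co-compact hyperbolic $3$-manifold. Then
\[
V_R(M)\leq 2\pi\abs{\chi(\partial_\infty M)}\,\Phi(\delta(M))~,
\]
with equality if and only if the limit set is a round circle.
\end{thm}

The closest earlier result is Canary's inequality $\lambda_0(M)\leq4\pi\abs{\chi(\partial_\infty M)}/V_C(M)$ between the bottom of the spectrum and the volume of the convex core \cite{Can}. As $\lambda_0\leq1$ always holds, it gives information only when $V_C>4\pi\abs\chi$. Theorem \ref{main} is effective for all values of $\delta$, and its right-hand side changes sign at $\delta=1$.

\begin{cor}\label{sign}
Every Schottky manifold with $\delta(M)\leq1$ has negative renormalized volume.
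\end{cor}

Thus a Schottky filling is negative as soon as its Poincar\'e series converges at exponent $1$, which is the classical condition for expanding abelian differentials as sums over the group \cite{Schottky}. (The preprint \cite{Hou} claims that every Riemann surface has such a filling. We neither use nor vouch for that claim.)

Like Canary, we use a test function depending on a distance. We measure the distance from infinity, and we continue it through the whole convex core. Volume comparison from infinity is familiar for conformally compact Einstein manifolds, see \cite{WY,Wang}. Here it expresses $V_R$ as an expectation with respect to a probability measure on the real line, and $\delta$ imposes a linear constraint on that measure.

\smallskip
\textbf{Connection to the topology of $3$-manifolds.}
Read in the other direction, Theorem \ref{main} bounds the Hausdorff dimension from below. Canary, Minsky and Taylor \cite{CMT} proved that, for incompressible boundary, the infimum of $\delta$ over a deformation space is $1$ exactly for generalized books of $I$-bundles. These are the manifolds with empty \emph{guts} (see Section \ref{ss:volume}). We obtain a quantitative form of the obstruction, with no dependence on the genus.

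\begin{thm}\label{gap}
Let $M$ be a convex co-compact hyperbolic $3$-manifold with incompressible boundary, and let $v_8=3.6638\ldots$ be the volume of the regular ideal octahedron. Then
\[
\Phi(\delta(M))\geq\frac{v_8}{4\pi}\cdot\frac{\chi(\guts M)}{\chi(M)}~.
\]
In particular, if $M$ is acylindrical, then $\delta(M)>1.276$.
\end{thm}

So a Sierpi\'nski carpet which is the limit set of a convex co-compact Kleinian group has dimension greater than $1.276$. By contrast, carpet boundaries of hyperbolic groups can have conformal dimension arbitrarily close to $1$ \cite{BK}. The constant is within $0.03$ of the best possible. Indeed, the groups generated by reflections in four circles meeting pairwise at angle $\pi/n$, $n\geq4$, have carpet limit sets and converge strongly to the Apollonian group. Their dimensions therefore tend to $1.3056\ldots$, by \cite{McM1,McM3}.

\smallskip
\textbf{Connection to Maldacena's conjecture.}
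Our last result produces negative fillings with no hypothesis on the surface, at the price of a finite cover. Its proof is independent of Theorem \ref{main}.

\begin{thm}\label{virtual}
For every $g\geq2$ there is an integer $d(g)$ such that every closed Riemann surface of genus $g$ has a connected unramified cover of degree $d(g)$ which is the conformal boundary of a Schottky manifold of negative renormalized volume.
\end{thm}

This does not settle the conjecture itself, which asks for degree one, and the proof gives no explicit value of $d(g)$.

From \cite{CGS} we take the idea of comparing a surface, through earthquakes, with one that has a reflection. We construct a cover which is nearly the double of a bordered surface $F$, reglued along $\partial F$ with twists smaller than $\eta$. The double has a filling with $V_R\leq-\ell(\partial F)/2$, while the twists cost $O(\eta\,\ell(\partial F))$. The cover is assembled from matching pieces, in the spirit of Kahn and Markovic's proof of the Ehrenpreis conjecture \cite{KaM}, which we do not use. Our pieces are arranged along trees, so they can be matched by solving linear equations, as in the work of L.~Bowen \cite{Bow}.

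\subsection{Outline of the paper}
Section \ref{s:background} collects the results that we quote, and a Lipschitz estimate for $V_R$. Section \ref{s:toy} treats a warped product in which Theorem \ref{main} is an equality, and extracts from it our test function. Theorem \ref{main} is proved in Section \ref{s:main}. In Section \ref{s:covers} we construct the almost symmetric covers. Theorems \ref{gap} and \ref{virtual} are deduced in Section \ref{s:applications}.

\section{Notation and background}\label{s:background}

\subsection{Hyperbolic $3$-manifolds}
All convex co-compact manifolds $M=\HH^3/\Gamma$ are assumed orientable, non-elementary and of infinite volume. We write $\Lambda$ for the limit set, $\Omega$ for its complement, and $\partial_\infty M=\Omega/\Gamma$. The dimension $\delta=\delta(M)$ of $\Lambda$ lies in $(0,2)$.

By Patterson--Sullivan theory \cite{Sul}, $\Lambda$ carries a $\Gamma$-conformal measure of dimension $\delta$. Integrating the $\delta$-th power of the Poisson kernel against it gives a smooth function $u>0$ on $M$ with
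\begin{equation}\label{PS}
\Delta u=-\delta(2-\delta)\,u~,\qquad \abs{\nabla\log u}\leq\delta~.
\end{equation}
The gradient bound holds because the logarithm of the Poisson kernel has unit gradient.

\subsection{The renormalized volume}\label{ss:volume}
We equip $\partial_\infty M$ with its hyperbolic metric $\sigma\abs{dz}^2$, of area form $dA$ and total area
\[
A=2\pi\abs{\chi(\partial_\infty M)}~.
\]
Let $S=q\,dz^2$ be the Schwarzian derivative of the developing map of $\partial_\infty M$, and $\norm{S(z)}=\abs{q(z)}/\sigma(z)$.

Epstein's construction \cite{Eps,KS} associates to the hyperbolic metric an exhaustion of $M$ by compact convex sets $N_t$, $t\geq t_0$, with smooth boundary, such that $N_{t+t'}$ is the $t'$-neighborhood of $N_t$. For $z\in\partial_\infty M$, let $\gamma_z\colon\R\to M$ be the unit speed geodesic tending to $z$ which crosses each $\partial N_t$ orthogonally at time $t$. The map $z\mapsto\gamma_z(t)$ stretches two orthogonal directions by the factors $\cosh t\pm e^{-t}\norm{S(z)}$; see also \cite[Section 2.1]{BBB}. These are solutions of the Jacobi equation, so the formula is valid for all real $t$. Hence the Jacobian of $(z,t)\mapsto\gamma_z(t)$ with respect to $dA\,dt$ is
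\begin{equation}\label{jac}
J(z,t)=\cosh^2t-e^{-2t}\norm{S(z)}^2~.
\end{equation}
If $H$ is the average of the principal curvatures, the renormalized volume is
\begin{equation}\label{defVR}
V_R(M)=\Vol(N_t)-\frac12\int_{\partial N_t}H-\frac{At}2~,
\end{equation}
which does not depend on $t$. This is the normalization of \cite{CG}, in which Fuchsian manifolds have $V_R=0$.

Suppose that $M$ has incompressible boundary. Its \emph{guts} are the components of negative Euler characteristic of the complement of the characteristic submanifold. They carry a finite volume hyperbolic metric with geodesic boundary, and their doubles are the hyperbolic pieces of the double of $M$. If $M$ is \emph{acylindrical}, that is, if it also has no essential annulus, then $\guts M$ is all of $M$.

We will use the following known facts.

\begin{thm}\label{facts}
Let $M$ be a convex co-compact hyperbolic $3$-manifold.
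\begin{enumerate}
\item[(a)] \cite{KS,Sch} For a Beltrami differential $\mu$ on $\partial_\infty M$ one has $dV_R(\mu)=\operatorname{Re}\int S\mu$.
\item[(b)] \cite[Lemma 5.1]{KrM} If $\partial_\infty M$ has systole at least $s$, then $\norm{S(z)}\leq\frac32\coth^2(s/4)$.
\item[(c)] \cite{Sch}, \cite[Section 3.2]{BBB} If $L$ is the length of the bending lamination of the convex core, then $V_R(M)\leq V_C(M)-L/4$.
\item[(d)] \cite{BBB} If the boundary is incompressible, then $V_R(M)\geq\Vol(\guts M)$.
\end{enumerate}
\end{thm}

In (c) the convex core may be a totally geodesic surface with boundary, as in \cite{CGS}. In that case $V_C=0$, and $L$ is $\pi$ times the length of that boundary.

\subsection{A Lipschitz type lemma}

\begin{lem}\label{lipschitz}
For every $s>0$ there is $C>0$ with the following property. Let $M$ be convex co-compact, and let $Y=\partial_\infty M$ have systole at least $s$. Let $\mu$ be a Beltrami differential on $Y$ with
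\[
\abs\mu\leq\tfrac13~,\qquad \abs\mu\leq\sum_j\epsilon_j\mathbf 1_{B_j}~,
\]
where the $B_j$ are balls of radius $1$ and $\epsilon_j\geq0$. If $M'$ is the quasiconformal deformation of $M$ by $\mu$, then $\abs{V_R(M')-V_R(M)}\leq C\sum_j\epsilon_j$.
\end{lem}

\begin{proof}
For $t\in[0,1]$ let $f_t\colon Y\to Y_t$ have Beltrami coefficient $t\mu$. It is $2$-quasiconformal. Hence $Y_t$ has systole at least $s/2$, and $f_t(B_j)$ lies in a ball of universally bounded radius. The tangent vector to the path $Y_t$ is represented by a Beltrami differential of modulus at most $\frac98\abs\mu\circ f_t^{-1}$. Its $L^1$ norm for the hyperbolic area of $Y_t$ is therefore at most a universal multiple of $\sum_j\epsilon_j$. We conclude by integrating (a) of Theorem \ref{facts}, using (b).
\end{proof}

\subsection{Diagonal orbits}
Let $G=\mathrm{PSL}(2,\R)$. The diagonal is a maximal connected subgroup of $G\times G$, and it is its own normalizer. The theorems of Ratner \cite{Rat} and of Mozes and Shah \cite{MS} thus take the following form.

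\begin{thm}\label{ratner}
Let $\Gamma_1,\Gamma_2<G$ be cocompact lattices, and let $G$ act diagonally on $\Gamma_1\backslash G\times\Gamma_2\backslash G$. Every orbit is closed or dense, and every non-empty open set meets all but finitely many closed orbits. In particular, a proper closed invariant subset is a finite union of closed orbits.
\end{thm}

\section{Toy model: a truncated Fuchsian manifold}\label{s:toy}

Let $(X,h)$ be a closed hyperbolic surface of area $A$, and consider $X\times[b,\infty)$ with the hyperbolic metric $dt^2+\cosh^2(t)\,h$. Put
\[
v(t)=\int_0^t\cosh^2x\,dx=\frac t2+\frac{\sinh2t}4~.
\]
The volume below height $t$ is $A(v(t)-v(b))$, so \eqref{defVR} assigns to this space the renormalized volume $-Av(b)$.

Now fix $\delta\in(0,2)$ and set $\lambda=\delta(2-\delta)$. The function $e^{(1-\delta)t}/\cosh t$ is an eigenfunction of $-\Delta$ with eigenvalue $\lambda$, and it decays like $e^{-\delta t}$. It satisfies the Neumann condition at $t=b$ exactly when
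\begin{equation}\label{defb}
\tanh b=1-\delta~,\qquad\text{and then}\qquad -v(b)=\Phi(\delta)~.
\end{equation}
Theorem \ref{main} thus says that no convex co-compact manifold has larger renormalized volume than the model with the same $A$ and $\delta$.

From now on $b$ is given by \eqref{defb}, and we define
\[
f(t)=\begin{cases}e^{(1-\delta)t}/\cosh t&\text{if }t\geq b~,\\ f(b)&\text{if }t\leq b~,\end{cases}
\qquad
\Psi(t)=\int_b^t\left(\lambda f(x)^2-f'(x)^2\right)\cosh^2x\,dx~.
\]

\begin{lem}\label{model}
For $t\geq b$ we have $\Psi(t)=e^{2(1-\delta)t}(\delta-1+\tanh t)$. For all real $t$,
\[
\Psi(t)\leq\lambda f(b)^2\,\bigl(v(t)-v(b)\bigr)~,
\]
with equality if and only if $t\leq b$.
\end{lem}

\begin{proof}
On $[b,\infty)$ we have $f'/f=1-\delta-\tanh t$ and $(f'\cosh^2t)'=-\lambda f\cosh^2t$. Hence $-ff'\cosh^2t$ vanishes at $b$ and has the same derivative as $\Psi$, which gives the first formula. For $t\leq b$ the function $f$ is constant, and the inequality is an equality. For $t>b$ we have $0<f(t)<f(b)$, so $\Psi'(t)<\lambda f(b)^2v'(t)$.
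\end{proof}

\section{Renormalized volume and Hausdorff dimension}\label{s:main}

In this section $M$ is any convex co-compact hyperbolic $3$-manifold. We first show that, for functions of the distance from infinity, $M$ behaves like an average of the models of Section \ref{s:toy}.

\subsection{The distance from infinity}
Let $r\colon M\to\R$ be $t_0$ plus the signed distance to $\partial N_{t_0}$, counted positively outside $N_{t_0}$. It is Lipschitz and bounded below, it has $\abs{\nabla r}=1$ almost everywhere, and $N_t=\{r\leq t\}$ for $t\geq t_0$. The \emph{cut time} of $z\in\partial_\infty M$ is
\[
c(z)=\inf\{t\ :\ r(\gamma_z(t))=t\}~.
\]
We recall the standard properties of the cut locus of a compact hypersurface. The function $c$ is continuous. The map $(z,t)\mapsto\gamma_z(t)$ is a diffeomorphism from $\{t>c(z)\}$ onto an open set of full measure, on which $r=t$ and $J>0$. Finally, $\gamma_z(c(z))$ is either a focal point, or is reached at the same time by a second minimizing geodesic $\gamma_{z'}$.

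Define
\[
\theta(t)=\frac1A\int_{\{c(z)<t\}}\left(1-\frac{e^{-2t}}{\cosh^2t}\norm{S(z)}^2\right)dA(z)~.
\]
By \eqref{jac}, for every continuous function $w$ and every $T\geq t_0$,
\begin{equation}\label{coarea}
\int_{N_T}w(r)\,d\Vol=A\int_{-\infty}^Tw(t)\,\theta(t)\cosh^2t\,dt~,
\qquad \Area(\partial N_T)=A\,\theta(T)\cosh^2T~.
\end{equation}

\begin{prop}\label{expectation}
The Stieltjes measure $d\theta$ is a probability measure on $\R$. Its support is bounded below, it has density $O(e^{-4t})$ for large $t$, and
\[
V_R(M)=-A\int_\R v\,d\theta~.
\]
\end{prop}

\begin{proof}
The integrand defining $\theta$ is positive on $\{c(z)<t\}$. It is non-decreasing in $t$, because $e^{-t}/\cosh t$ decreases. The domain of integration also grows with $t$, so $\theta$ is non-decreasing. It vanishes for $t\leq\min r$. For $t>t_0$ it equals $1-\kappa e^{-2t}/\cosh^2t$, where $\kappa$ is the mean of $\norm S^2$. This proves the assertions on $d\theta$.

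Integrating by parts in \eqref{coarea}, we get, as $T\to\infty$,
\[
\Vol(N_T)=A\,\theta(T)v(T)-A\int_{-\infty}^Tv\,d\theta=Av(T)-A\int_\R v\,d\theta+o(1)~.
\]
By the first variation of area,
\[
\frac12\int_{\partial N_T}H=\frac14\frac d{dT}\Area(\partial N_T)=\frac A4\sinh2T+o(1)~.
\]
Substituting both expressions in \eqref{defVR} gives the formula.
\end{proof}

\subsection{The main inequality}
Let $\delta=\delta(M)$, let $\lambda,b,f,\Psi$ be as in Section \ref{s:toy}, and let $u$ be as in \eqref{PS}. Our test function is $\psi=f\circ r$.

\begin{lem}\label{constraint}
We have
\[
\int_Mu^2\abs{\nabla(\psi/u)}^2d\Vol\leq A\int_\R\Psi\,d\theta~.
\]
\end{lem}

\begin{proof}
Since $\Delta u=-\lambda u$ and $\psi$ is locally Lipschitz,
\[
u^2\abs{\nabla(\psi/u)}^2=\abs{\nabla\psi}^2-\lambda\psi^2-\operatorname{div}\left(\psi^2\,\nabla\log u\right)
\]
almost everywhere. We integrate over $N_T$ and use $\abs{\nabla\log u}\leq\delta$ on the boundary. By \eqref{coarea},
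\begin{align*}
\frac1A\int_{N_T}u^2\abs{\nabla(\psi/u)}^2d\Vol
&\leq-\int_{-\infty}^T\Psi'(t)\,\theta(t)\,dt+\delta\,\theta(T)f(T)^2\cosh^2T\\
&=\int_{-\infty}^T\Psi\,d\theta+\theta(T)\left(\delta e^{2(1-\delta)T}-\Psi(T)\right)~.
\end{align*}
By Lemma \ref{model}, for large $T$ the last bracket equals $e^{2(1-\delta)T}(1-\tanh T)=O(e^{-2\delta T})$. The integral of $\Psi$ converges, as $\Psi=O(e^{2t})$ at $+\infty$. Letting $T\to\infty$ proves the lemma.
\end{proof}

\begin{restate}{\ref{main}}
Let $M$ be a convex co-compact hyperbolic $3$-manifold. Then $V_R(M)\leq A\,\Phi(\delta(M))$, with equality if and only if the limit set is a round circle.
\end{restate}

\begin{proof}
Lemma \ref{constraint}, Lemma \ref{model}, Proposition \ref{expectation} and \eqref{defb} give
\begin{equation}\label{chain}
0\leq A\int\Psi\,d\theta\leq\lambda f(b)^2A\int\bigl(v-v(b)\bigr)\,d\theta
=\lambda f(b)^2\bigl(A\,\Phi(\delta)-V_R(M)\bigr)~.
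\end{equation}
As $\lambda>0$, this is the inequality. If $\Lambda$ is a round circle, then $\delta=1$ and $V_R=0$, so equality holds.

Conversely, assume equality. By \eqref{chain} and the equality case of Lemma \ref{model}, $d\theta$ gives no mass to $(b,\infty)$. So $\theta=1$ there, which forces $S=0$ and $c\leq b$. By Lemma \ref{constraint}, $\psi$ is a multiple of $u$, so it is not constant on any open set. The open set $\{r<b\}$ is therefore empty, and $c=b$ everywhere.

Since $S=0$, each component $D$ of $\Omega$ is a round disk. The lifts of the $\gamma_z$ ending in $D$ are the normals to the plane bounded by $\partial D$, and $t$ is the signed distance to that plane. Let $\Sigma_D\subset\HH^3$ be the surface at signed distance $b$. There are no focal points, and distinct normals to a plane do not meet. Hence each point of $\Sigma_D$ lies on $\Sigma_{D'}$ for some $D'\neq D$. There are countably many components, so by Baire's theorem $\Sigma_D$ shares an open subset with one $\Sigma_{D'}$. If $b\neq0$, an open subset of $\Sigma_D$ determines $D$, which is a contradiction. So $b=0$, the disks $D$ and $D'$ are complementary, and $\Lambda=\partial D$.
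\end{proof}

Corollary \ref{sign} follows, because $\Phi\leq0$ on $(0,1]$ and the limit set of a Schottky group is a Cantor set.

\section{Almost symmetric covers}\label{s:covers}

Throughout this section $(X,h)$ is a closed oriented hyperbolic surface and $s=\min\{1,\sys X\}$. The letter $C$ denotes constants that depend only on $s$. We fix $\eta\in(0,s/4)$, sufficiently small in terms of $s$. Our goal is the following statement.

\begin{prop}\label{cover}
There are a compact connected oriented surface $F$ with non-empty boundary, a metric $k$ on its double $Y$, and an orientation preserving covering $p\colon Y\to X$, such that:
\begin{enumerate}
\item[(i)] $k$ is invariant under the reflection of $Y$, and has curvature at most $-1/2$;
\item[(ii)] the Beltrami coefficient $\mu$ of the identity $(Y,p^*h)\to(Y,k)$ satisfies $\abs\mu\leq1/3$ and $\abs\mu\leq\sum_j\epsilon_j\mathbf 1_{B_j}$, for unit balls $B_j$ and weights $\epsilon_j\geq0$ with
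\[
\sum_j\epsilon_j\leq C\eta\,\ell_k(\partial F)~.
\]
\end{enumerate}
\end{prop}

We first find infinite covers of this kind. We then extract compact pieces from them, and reassemble finitely many of the pieces.

\subsection{Mirrors}
Let $\cZ$ be the space of pairs $\xi=(\pi_+,\pi_-)$ of locally isometric coverings $\HH^2\to X$, where $\pi_+$ preserves the orientation and $\pi_-$ reverses it. The group $G\times G$ acts transitively on $\cZ$ by precomposition. This identifies $\cZ$ with a compact space as in Theorem \ref{ratner}. We give it the invariant probability measure, and write $\xi g$ for the diagonal action.

\begin{defin}
A \emph{near reflection} of $\xi$ is an orientation reversing isometry $a$ of $\HH^2$, of translation length less than $\eta$, such that $\pi_+\circ a=\pi_-$. Its axis is a \emph{mirror} of $\xi$.
\end{defin}

\begin{lem}\label{separated}
The axes of two distinct near reflections of $\xi$ are at distance at least $s/4$.
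\end{lem}

\begin{proof}
Let $x$ and $x'$ lie on the axes of $a\neq a'$. The points $ax$ and $a'x$ differ by a non-trivial deck transformation of $\pi_+$. Hence
\[
s\leq d(ax,a'x)\leq d(ax,x)+d(x,x')+d(x',a'x')+d(a'x',a'x)\leq2\eta+2d(x,x')~.\qedhere
\]
\end{proof}

The mirrors thus cut $\HH^2$ into closed convex \emph{regions}. Let $Q$ be a region, and let $DQ=Q\cup\overline Q$ be its double, a complete hyperbolic surface. For each line $m\subset\partial Q$, write the near reflection with axis $m$ as $\iota_m\circ T_m$, where $\iota_m$ is the reflection in $m$ and $T_m$ is the translation along $m$ by $t_m\in(-\eta,\eta)$.

Put $\rho=s/20$. Fix a smooth function $\beta$ on $[0,\infty)$ which is $1$ near $0$ and vanishes on $[\rho,\infty)$. Let $E\colon Q\to Q$ be given by $(x,y)\mapsto(x-t_m\beta(y),y)$ in Fermi coordinates on the $\rho$-neighborhood of each $m$, and by the identity elsewhere. We define
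\[
\Pi\colon DQ\to X~,\qquad \Pi=\pi_+\ \text{ on }Q~,\qquad \Pi=\pi_-\circ E\ \text{ on }\overline Q~.
\]
Near $m$ we have $\pi_-\circ E=\pi_+\circ\iota_m$, so $\Pi$ is smooth and preserves the orientation. It is locally $(1+C\eta)$-bi-Lipschitz, and it is a local isometry outside the $\rho$-neighborhood of $\partial Q$. Its derivatives of each order are bounded independently of $\xi$ and $Q$.

\subsection{Points far from the mirrors}
Let $D_\xi(x)\in[0,\infty]$ be the distance from $x\in\HH^2$ to the union of the mirrors of $\xi$. It need not be bounded, and the next lemma replaces such a bound.

\begin{lem}\label{holes}
There are an integer $R\geq1$ and a $G$-invariant Borel set $\cZ_0\subset\cZ$ of full measure such that, for $\xi\in\cZ_0$, the function $D_\xi$ is bounded on each connected subset of $\{D_\xi\geq R\}$.
\end{lem}

\begin{proof}
Fix $o\in\HH^2$ and put $D(\xi)=D_\xi(o)$, so that $D_\xi(go)=D(\xi g)$. Near reflections persist under small changes of $\xi$, and their axes move continuously. Hence $D$ is upper semicontinuous. The set $K=\{D=\infty\}$ is closed and invariant. It is a proper subset of $\cZ$, since we may take $\pi_-=\pi_+\circ\iota_m$. By Theorem \ref{ratner} it is a finite, possibly empty, union of closed orbits.

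For small $\epsilon$, the map $(\zeta,V)\mapsto\zeta\cdot(1,\exp V)$ is a diffeomorphism from $K\times\{V\in\mathfrak{sl}(2,\R):\abs V<\epsilon\}$ onto a neighborhood $U$ of $K$. In these coordinates an element $g\in G$ close to the identity acts by $(\zeta,V)\mapsto(\zeta g,g^{-1}Vg)$. So $\det V$ is locally constant along the orbits in $U$.

The set $\{\det V=0\}$ is null and contains $K$. By local constancy, its saturation is the union of its translates by a countable dense subset of $G$, and is null as well. Let $\cZ_0$ be the complement of this saturation.

The compact sets $\{D\geq R\}$ decrease to $K$, so we can choose $R$ with $\{D\geq R\}\subset U$. Let $\xi\in\cZ_0$, let $W\subset\{D_\xi\geq R\}$ be connected, and let $\widetilde W=\{g\in G:go\in W\}$, which is connected too. Then $\det V$ is a non-zero constant on $\xi\widetilde W$, so $\abs V$ is bounded away from zero there. Hence $\xi\widetilde W$ lies in a compact subset of $\cZ\setminus K$. On such a set the upper semicontinuous function $D$ is bounded.
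\end{proof}

\subsection{Right-angled polygons}
Let $\xi\in\cZ_0$ and let $Q$ be a region. Consider the Voronoi decomposition of $Q$ according to the nearest boundary line. It is locally finite, by Lemma \ref{separated}, and its cells are convex, so two cells share at most one edge. By Lemma \ref{holes} there is no ray along which $D_\xi$ tends to infinity. Therefore $Q$ has more than one boundary line, and every edge between two cells is a compact segment.

To each such edge we associate an \emph{arc}, the common perpendicular of the two lines. At a Voronoi vertex, three or more nearest lines occur in a cyclic order. The arcs between consecutive lines, together with segments of the lines, bound a compact right-angled polygon $P\subset Q$. We call it a \emph{polygon} of $\xi$, and we call the vertex its \emph{center}. Each arc is a side of exactly two polygons, whose centers are the endpoints of its edge, and they lie on opposite sides of the arc.

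\begin{lem}\label{third}
Let $\alpha$ be the arc joining $m_1$ to $m_2$, and let $m$ be any other boundary line of $Q$. Then $d(\alpha,m)>1/5$.
\end{lem}

\begin{proof}
In the hyperboloid model, let $\alpha=\{(\cosh t,\sinh t,0):\abs t\leq l\}$. On $Q$, the hyperbolic sine of the distance to $m$ is a linear form $a_0x_0+a_1x_1+a_2x_2$, with $-a_0^2+a_1^2+a_2^2=1$. The coefficients for $m_1$ and $m_2$ are $(\sinh l,\pm\cosh l,0)$. As $m$ is disjoint from both lines, $-a_0\sinh l\pm a_1\cosh l\leq-1$. Thus
\[
a_0\geq1/\sinh l~,\qquad \abs{a_1}\leq a_0\tanh l~.
\]
The edge of $\alpha$ contains a point $(\cosh y,0,\sinh y)$, which is at least as far from $m$ as from $m_1$. This gives $a_0+\abs{a_2}\geq\sinh l$, and so $2a_0+1\geq\sinh l$.

On $\alpha$ the linear form is at least
\[
a_0\left(\cosh t-\tanh l\,\sinh\abs t\right)=a_0\frac{\cosh(l-\abs t)}{\cosh l}\geq\frac{a_0}{\cosh l}~.
\]
We use $a_0\geq1/\sinh l$ if $\sinh l\leq2$, and $a_0\geq(\sinh l-1)/2$ otherwise. In both cases $a_0/\cosh l\geq1/(2\sqrt5)>\sinh(1/5)$.
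\end{proof}

The double $DP\subset DQ$ of a polygon is a compact planar surface whose boundary geodesics are the doubled arcs. Since $\rho<1/5$, Lemma \ref{third} shows that the $\rho$-neighborhood of a line of $\partial Q$ can meet $P$ only if that line contains a side of $P$. As the angles of $P$ are right, we obtain:
\begin{equation}\label{support}
\Pi|_{DP}\ \text{ is a local isometry outside the $\rho$-neighborhood in $DP$ of }P\cap\partial Q~.
\end{equation}

Call an arc \emph{long} if its length exceeds $2R$, and \emph{short} otherwise. A \emph{cluster} is an equivalence class of polygons for the relation generated by sharing a long arc. The edge of a long arc lies in $\{D_\xi\geq R\}$. So Lemma \ref{holes} shows that $D_\xi$ is bounded on the centers of the polygons in a cluster.

\begin{defin}
The \emph{level} of a cluster is the least integer $n>R$ such that $D_\xi\leq n$ at all its centers. Its polygons and its long arcs are given the same level. All short arcs are given level $R$.
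\end{defin}

An arc of level $n$ has length in $[s/4,2n]$. By Lemma \ref{separated}, the number of sides of a polygon of level $n$ is bounded in terms of $n$ and $s$. So is the number of arcs of level $n$ with midpoint in a given unit ball.

\subsection{Matching the polygons}
Put
\[
r_n=\arsinh\frac1{\sinh2n}~,\qquad \cC_n=(\R/2\Z)\times[-r_n,r_n]~,\qquad \varepsilon_n=\frac{\eta\,r_n}n~.
\]
By the collar lemma \cite[Chapter 4]{Bus}, the double of an arc of level $n$ has an embedded collar of half-width $r_n$, and the half-collars inside any $DP$ are disjoint.

Let $\alpha$ be a co-oriented arc of level $n$ and length $l$. We parametrize its collar by $\cC_n$, using positively oriented Fermi coordinates $(x,y)$, with $x$ rescaled so that $\alpha=[0,1]\times\{0\}$, and with $y>0$ on the positive side. The reflection of $DQ$ becomes $(x,y)\mapsto(-x,y)$. We obtain a metric and a map
\[
k_\alpha=l^2\cosh^2y\,dx^2+dy^2~,\qquad \Pi_\alpha\colon\cC_n\to X~.
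\]
For fixed $n$, the pairs $(k_\alpha,\Pi_\alpha)$ form a relatively compact set in the $C^2$ topology.

Two close pairs can be \emph{spliced}. Fix a cut-off function of $y$ which is $1$ near $r_n$ and $0$ near $-r_n$. Use it to interpolate linearly between the two metrics, and along short geodesics of $X$ between the two maps. The spliced metric is invariant under the reflection. As the distance between the two pairs tends to zero, the spliced pair approaches both of them uniformly in $C^2$.

We can therefore partition the pairs of level $n$ into finitely many Borel sets, so small that any splice of two pairs in the same set has the following properties:
\begin{enumerate}
\item[(S1)] the metric has curvature at most $-1/2$, and the map is orientation preserving and locally $\sqrt2$-bi-Lipschitz;
\item[(S2)] at each point, the modulus of the Beltrami coefficient of the map differs by at most $\varepsilon_n$ from that of either original pair.
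\end{enumerate}

The \emph{type} $\tau$ of a co-oriented arc consists of its level, the set of the partition containing its pair, and the set containing the pair of the oppositely co-oriented arc. Reversing the co-orientation gives an involution $\tau\mapsto\bar\tau$. The \emph{kind} $\kappa$ of a polygon consists of its level and the numbers $N_\tau(\kappa)$ of its arcs of each type $\tau$, co-oriented inwards. There are finitely many types and finitely many kinds of each level.

\begin{lem}\label{balance}
There is a finite non-empty list of polygons, possibly with repetitions and belonging to different points of $\cZ_0$, whose arcs can be paired so that paired arcs have opposite types.
\end{lem}

\begin{proof}
Choose $\xi\in\cZ_0$ at random. Let $w(\kappa)$ be the expected number, per unit area of $\HH^2$, of centers of polygons of kind $\kappa$. These numbers are not all zero. By the mass transport principle \cite{BS}, the sum $\sum_\kappa w(\kappa)N_\tau(\kappa)$ is the expected number, per unit area, of midpoints of co-oriented arcs of type $\tau$. This number is finite, and it is the same for $\tau$ and for $\bar\tau$. Hence
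\begin{equation}\label{system}
\sum_\kappa w(\kappa)\bigl(N_\tau(\kappa)-N_{\bar\tau}(\kappa)\bigr)=0\qquad\text{for every type }\tau~,
\end{equation}
with absolute convergence. We want a solution with finite support.

If $\tau$ has level $n>R$, only kinds of level $n$ occur in \eqref{system}. So these equations survive if the weights of each level $n$ are multiplied by a constant $c_n\geq0$. There remain finitely many equations, those of level $R$. For each level $n$ on which $w$ is not identically zero, let $\mathbf b_n$ be the vector of its contributions to these equations. The $\mathbf b_n$ lie in a finite-dimensional space, and $\sum_n\mathbf b_n=0$.

We claim that $0$ is a convex combination of finitely many $\mathbf b_n$. Otherwise there is a non-zero linear form on their span which is non-negative on all of them. It is positive on at least one of them, and this contradicts $\sum_n\mathbf b_n=0$.

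Taking for $c_n$ the coefficients of this combination gives a non-zero, non-negative solution of \eqref{system} with finite support. The equations have integer coefficients, so there is a solution in non-negative even integers with the same support. For each kind in the support, choose one polygon of that kind and take the prescribed number of copies. The list has as many arcs of type $\tau$ as of type $\bar\tau$, and this number is even, which settles the case $\tau=\bar\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
Glue the doubles $DP$ of the polygons of Lemma \ref{balance} along the paired boundary curves, using the coordinates of $\cC_n$, and splice the metrics and the maps on each cylinder. The gluings respect the orientations and the reflections. A connected component of the result is thus the double $Y$ of a compact oriented surface $F$, made of polygons. It carries a symmetric metric $k$ and a map $p\colon Y\to X$.

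By (S1), the curvature is at most $-1/2$, and $p$ is a locally $\sqrt2$-bi-Lipschitz local diffeomorphism of closed surfaces. So $p$ is a covering and $\abs\mu\leq1/3$. By \eqref{support} and (S2),
\[
\abs\mu\leq C\eta\,\mathbf 1_{W}+\sum_{\cC}\varepsilon_{n(\cC)}\mathbf 1_{\cC}~,
\]
where $W$ is the $1$-neighborhood of $\partial F$, the sum is over the gluing cylinders, and $n(\cC)$ is the level of $\cC$.

Each component of $\partial F$ is a closed $k$-geodesic. It is therefore essential in $Y$, and has length at least $s/\sqrt2$. Hence $W$ is covered by at most $C\ell_k(\partial F)$ unit balls, to which we give the weight $C\eta$.

A cylinder of level $n$ is covered by at most $Cn$ unit balls, to which we give the weight $\varepsilon_n$. Their total weight is at most $C\eta\,r_n$. The cylinders are disjoint, and one of level $n$ meets $\partial F$ in two segments of total length $4r_n$. So all the cylinders together contribute at most $C\eta\,\ell_k(\partial F)$.
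\end{proof}

\section{Applications}\label{s:applications}

\subsection{A gap for the dimension of limit sets}

\begin{proof}[Proof of Theorem \ref{gap}]
Miyamoto \cite{Miy} proved that a finite volume hyperbolic $3$-manifold $N$ with geodesic boundary satisfies $\Vol(N)\geq v_8\abs{\chi(N)}$. We have $\chi(\partial_\infty M)=2\chi(M)$. Part (d) of Theorem \ref{facts} and Theorem \ref{main} then give
\[
v_8\abs{\chi(\guts M)}\leq\Vol(\guts M)\leq V_R(M)\leq4\pi\abs{\chi(M)}\,\Phi(\delta(M))~.
\]
If $M$ is acylindrical, this reads $\Phi(\delta(M))\geq v_8/4\pi>0.2915$. The function $\Phi$ is increasing and $\Phi(1.276)<0.2911$, so $\delta(M)>1.276$.
\end{proof}

\subsection{Negative Schottky fillings of finite covers}

\begin{proof}[Proof of Theorem \ref{virtual}]
We first treat a single surface $X$. Let $F$, $Y$, $k$ and $p$ be given by Proposition \ref{cover}, and put $\ell=\ell_k(\partial F)$.

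Let $\Gamma_0$ be a Fuchsian group uniformizing the interior of $(F,k)$. Then $M_0=\HH^3/\Gamma_0$ is a Schottky manifold whose conformal boundary is the double $(Y,k)$. Its convex core is that of $\HH^2/\Gamma_0$. Let $\ell_0$ be the length of the boundary of this core. By (i) and the Ahlfors--Schwarz lemma, the conformal inclusion $\HH^2/\Gamma_0\to(Y,k)$ is $\sqrt2$-Lipschitz. The components of $\partial F$ are geodesics of a negatively curved metric, so they minimize length in their free homotopy classes. Hence $\ell\leq\sqrt2\,\ell_0$, and (c) of Theorem \ref{facts} gives
\[
V_R(M_0)\leq-\frac\pi4\,\ell_0\leq-\frac\ell2~.
\]

Let $M$ be the quasiconformal deformation of $M_0$ with conformal boundary $(Y,p^*h)$. It is a Schottky manifold. Its boundary is an unramified cover of $X$, and so has systole at least $s$. By (ii) and Lemma \ref{lipschitz},
\[
V_R(M)\leq V_R(M_0)+C\eta\,\ell\leq\left(C\eta-\tfrac12\right)\ell~.
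\]
Since $C$ depends only on $s$, this is negative when $\eta$ is small.

It remains to make the degree uniform. Let $\mathcal U_d$ be the set of surfaces of genus $g$ with a connected unramified cover of degree $d$ that bounds a Schottky manifold with $V_R<0$. It is open in moduli space, because quasiconformal deformations lift to covers and $V_R$ is continuous. We have just shown that the sets $\mathcal U_d$ cover moduli space. By the main theorem of \cite{CGS}, $\mathcal U_1$ contains all surfaces of genus $g$ with sufficiently small systole. By Mumford's compactness theorem, finitely many of the $\mathcal U_d$ therefore suffice.

Finally, $\mathcal U_d\subset\mathcal U_{jd}$ for all $j\geq1$. Indeed, a Schottky manifold has a connected cover of degree $j$, which is again a Schottky manifold and has $j$ times the renormalized volume. We take for $d(g)$ a common multiple of the finitely many degrees.
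\end{proof}

\end{document}
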